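\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Monodromy of the Bloch Variety]{Monodromy of the Bloch Variety and Algebraic Independence of Band Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
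We determine all algebraic relations among the band functions of $-\Delta+V$ on $\R^d$, for every dimension, every lattice and every bounded real periodic potential. With respect to the full period lattice there is a dichotomy. Either the variables separate, or analytic continuation in the quasi-momentum carries any finite list of distinct bands to any other. In the second case the variety of $N$-tuples of distinct Bloch eigenvalues is irreducible for every $N$, and the band functions are algebraically independent.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting and Main Theorem}
Let $d\ge1$, let $\Gamma\subset\R^d$ be a lattice, and let $V\in L^\infty(\R^d)$ be real-valued and $\Gamma$-periodic. The operator $-\Delta+V$ is described by its Floquet fibers
\[
H_V(k)=(-i\nabla+k)^2+V,\qquad k\in\C^d,
\]
which act in $L^2(\R^d/\Gamma)$ with domain $H^2(\R^d/\Gamma)$. Here $z^2=z\cdot z$, and the dot product is bilinear. For real $k$, the eigenvalues $E_1(k)\le E_2(k)\le\cdots$ of $H_V(k)$ are the \emph{band functions}. The \emph{Bloch variety} is the set of $(k,\lambda)\in\C^{d+1}$ with $\lambda\in\spec H_V(k)$.

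Irreducibility of the Bloch variety says that each band is an analytic continuation of each other band. In Galois-theoretic terms, the monodromy is transitive. This leaves open what the monodromy is, and which identities the bands can satisfy. To answer these questions one has to continue several bands along the same path. We therefore let $B^{(N)}$ be the closure in $\C^{d+N}$ of
\[
\{(k,\lambda_1,\dots,\lambda_N):\ \lambda_1,\dots,\lambda_N\text{ are distinct eigenvalues of }H_V(k)\}.
\]
This is an analytic set, and $B^{(1)}$ is the Bloch variety.

Two conditions on the potential will appear.
\begin{enumerate}
\item[$(A_1)$] $\Gamma$ is the group of all periods of $V$.
\item[$(A_2)$] $V$ is not \emph{separable}. That is, there is no subspace $\{0\}\ne U\ne\R^d$ such that $V(x'+x'')=V'(x')+V''(x'')$ for $x'\in U$ and $x''\in U^\perp$.
\end{enumerate}
The first is a normalization, which can be arranged unless $V$ is constant in some direction. The second is automatic if $d=1$. For a separable potential the eigenvalues are sums $\mu_i+\nu_j$, so they obey many linear identities. We show that this is the only obstruction.

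\begin{theorem}\label{t:intro}
Let $V$ be bounded and real, and assume $(A_1)$. The following are equivalent.
\begin{enumerate}
\item[\rm(i)] $V$ is not separable.
\item[\rm(ii)] $B^{(N)}$ is irreducible for every $N\ge1$.
\item[\rm(iii)] $B^{(2)}$ is irreducible modulo periodicity.
\item[\rm(iv)] The band functions $E_1,E_2,\dots$ are algebraically independent over the field of meromorphic functions on $\C^d$.
\item[\rm(v)] For almost every $k\in\R^d$, the numbers $E_1(k),E_2(k),\dots$ are algebraically independent over $\Q$.
\item[\rm(vi)] For some $k\in\R^d$, there is no relation $E_{n_1}(k)+E_{n_2}(k)=E_{n_3}(k)+E_{n_4}(k)$ with four distinct indices.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item No genericity, smallness or continuity of $V$ is assumed. The terms in (iii) and (iv) are defined in Section~\ref{sec:context}.
\item Theorem~\ref{t:relations} below drops both $(A_1)$ and $(A_2)$. It describes all algebraic relations among the bands of an arbitrary bounded real periodic potential.
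\item Reality of $V$ is necessary. The potential $e^{ix_1}+e^{ix_2}+e^{i(x_1+x_2)}$ is not separable. However, its fibers are triangular in the Fourier basis, and it has the Bloch variety of the zero potential (compare \cite{Gasymov}).
\end{enumerate}
\end{remark}

Statement (ii) means that the monodromy is as large as possible.

\begin{coro}\label{c:loop}
Assume $(A_1)$ and $(A_2)$, and let $k_0\in\C^d$. Let $(\lambda_1,\dots,\lambda_N)$ and $(\lambda_1',\dots,\lambda_N')$ be two lists, each consisting of distinct simple eigenvalues of $H_V(k_0)$. Then there is a single loop in $\C^d$, based at $k_0$, along which $\lambda_j$ continues analytically to $\lambda_j'$ for every $j$.
\end{coro}

For example, every transition energy $E_m-E_n$ with $m\neq n$ is a continuation of $E_2-E_1$. Every energy level of $N$ non-interacting fermions is a continuation of the lowest one, $E_1+\dots+E_N$. For most lattices there is nothing to check about the potential.

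\begin{coro}\label{c:lattice}
Suppose that $\Gamma$ is not an orthogonal sum of two nonzero sublattices; for instance, let $\Gamma$ be triangular, face-centered cubic or body-centered cubic. Then {\rm(i)--(vi)} hold for every bounded real potential whose group of periods is $\Gamma$.
\end{coro}

\subsection{Definitions and Context}\label{sec:context}
Let $\Lambda=\{m\in\R^d: m\cdot\gamma\in2\pi\Z\text{ for all }\gamma\in\Gamma\}$ be the dual lattice. Put $e_m(x)=e^{im\cdot x}$ and write $V=\sum_{m\in\Lambda}\widehat V(m)e_m$. A \emph{frequency} of $V$ is a nonzero $m$ with $\widehat V(m)\neq0$. Condition $(A_1)$ says that the frequencies generate $\Lambda$. Condition $(A_2)$ says that they are not contained in $U\cup U^\perp$ for any subspace $\{0\}\neq U\neq\R^d$. Multiplicities of eigenvalues are always algebraic.

\begin{definition}
The set $B^{(N)}$ is \emph{irreducible modulo periodicity} if the translations $k\mapsto k+m$, $m\in\Lambda$, act transitively on its irreducible components.
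\end{definition}

\begin{definition}
A family of functions on $\R^d$ is \emph{algebraically independent over the field of meromorphic functions} if the following holds. Whenever $f_1,\dots,f_N$ are members with distinct indices and $R(k,z_1,\dots,z_N)$ is a nonzero polynomial in $z$ with coefficients entire in $k$, we have $R(k,f_1(k),\dots,f_N(k))\ne0$ for almost every $k\in\R^d$.
\end{definition}

In one dimension, the Riemann surface of the band functions was studied by Kohn \cite{Kohn} and by Avron and Simon \cite{AS}. It is described explicitly by the conformal map of Marchenko and Ostrovskii \cite{MO}. In higher dimensions, work has centered on the case $N=1$, which is the subject of a conjecture of Kuchment \cite[Conjecture 5.17]{Kuchment}; see also \cite{Kuchment2}. Kn\"orrer and Trubowitz \cite{KT} proved irreducibility modulo periodicity for $d=2$. For discrete operators we mention the book \cite{GKT}, Liu's results in all dimensions \cite{LiuGAFA}, and the theorem of Fillman, Liu and Matos \cite{FLM} on finite-range operators, which was the starting point of this work. Generic periodic graph operators are treated in \cite{FaustLiu,Li}.

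The closest earlier result is the recent theorem of Liu \cite{Liu}: for $\Gamma=(2\pi\Z)^d$ and every continuous complex $V$, the set $B^{(1)}$ is irreducible modulo periodicity. Our subject is $N\ge2$, for which we know of no earlier result when $d\ge2$. In contrast with $N=1$, the answer depends on the potential. We do not treat the more general elliptic operators that appear in Kuchment's conjecture.

The proof has three steps. First, every component of $B^{(N)}$ reaches a region of large imaginary quasi-momenta, where eigenvalues carry the labels of plane waves. Second, each open gap of each one-dimensional average of $V$ gives a loop, which permutes the labels by a partial reflection. Third, these partial reflections generate a group containing the alternating group unless $V$ is separable.

Several ingredients come from earlier work. Large imaginary quasi-momenta were introduced by Thomas \cite{Thomas}. The recovery of averaged potentials at infinity goes back to \cite{ERT,KT}. The plan of driving each component to one perturbative branch, and the use of a positive trace over a component, appear in \cite{Liu}. There, integrality of $|m|^2$ keeps an eigenvalue from escaping to high energy. We use a gradient estimate for the logarithm of a trace instead, which works for every lattice. The commutator facts in the third step are classical; see \cite{DM}.

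Section~\ref{sec:main} states the general results. Section~\ref{sec:lemmas} contains the analytic lemmas, and Section~\ref{sec:proof} proves Theorem~\ref{t:main}. The partial reflections used in that proof are constructed in Section~\ref{sec:hill}. Section~\ref{sec:last} deduces the remaining statements and gives examples.

\section{Main Result}\label{sec:main}

We allow each eigenvalue to be taken at its own shifted quasi-momentum.

\begin{definition}
For $\alpha=(\alpha_1,\dots,\alpha_N)\in(\R^d)^N$, let
\[
\cB_\alpha(V)=\{(k,\lambda_1,\dots,\lambda_N)\in\C^{d+N}:\ \lambda_j\in\spec H_V(k+\alpha_j)\text{ for all }j\}.
\]
An irreducible component of $\cB_\alpha(V)$ is \emph{trivial} if it lies in $\{\lambda_i=\lambda_j\}$ for some $i\ne j$ with $\alpha_i-\alpha_j\in\Lambda$.
\end{definition}

Write $\xi\equiv\alpha$ if $\xi_j-\alpha_j\in\Lambda$ for all $j$. In that case $\cB_\xi(V)=\cB_\alpha(V)$, because $H_V(k+m)$ is unitarily equivalent to $H_V(k)$ for $m\in\Lambda$. The set $B^{(N)}$ is the union of the nontrivial components of $\cB_{(0,\dots,0)}(V)$.

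\begin{theorem}\label{t:main}
Let $V$ be bounded and real, and assume $(A_1)$ and $(A_2)$. For every $N$ and every $\alpha\in(\R^d)^N$, the set $\cB_\alpha(V)$ has exactly one nontrivial irreducible component.
\end{theorem}

Now let $V$ be any bounded real $\Gamma$-periodic function. Join two frequencies if they are not orthogonal. The connected components of this graph span mutually orthogonal subspaces $U_1,\dots,U_r$. Let $U_0$ be the orthogonal complement of their sum, and let $\pi_i$ be the orthogonal projection onto $U_i$. Then
\[
V=\widehat V(0)+\sum_{i=1}^rV_i\circ\pi_i .
\]
Each $V_i$ is an average of $V-\widehat V(0)$, so it is bounded and real. It satisfies $(A_1)$ and $(A_2)$ on $U_i$, with dual lattice $\Lambda_i$ generated by its frequencies. Denote its band functions by $E^i_n$.

Split the Fourier basis into cosets of $\Lambda_1\oplus\dots\oplus\Lambda_r$ and separate variables. This shows that, for real $k$, the eigenvalues of $H_V(k)$ are
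\begin{equation}\label{eq:separated}
\widehat V(0)+|\pi_0(k+\beta)|^2+\sum_{i=1}^rE^i_{n_i}(\pi_ik+\pi_i\beta),\qquad \beta\in\Lambda/(\Lambda_1\oplus\dots\oplus\Lambda_r),\quad n_i\ge1.
\end{equation}
The next theorem says that every algebraic relation among the bands is a formal consequence of \eqref{eq:separated}.

\begin{theorem}\label{t:relations}
The functions $k\mapsto E^i_n(\pi_ik+a)$, indexed by $1\le i\le r$, $n\ge1$ and $a\in U_i/\Lambda_i$, are algebraically independent over the field of meromorphic functions on $\C^d$.
\end{theorem}

\begin{remark}\label{r:notation}
The following notation is used in all the proofs.
\begin{enumerate}
\item $M>\|V\|_\infty$ is a fixed number.
\item For $b\in\R^d$, put $\Lambda_b=\Lambda\cap b^\perp$ and $V_b=\sum_{m\in\Lambda_b}\widehat V(m)e_m$. This is the average of $V$ in the direction $b$. So $V_b$ is real and $\|V_b\|_\infty\le\|V\|_\infty$, and the same $M$ serves for it.
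\item $P_b$ is the orthogonal projection onto the closed span of $\{e_m:m\in\Lambda_b\}$. It commutes with $H_{V_b}(k)$, and $K_b(k)$ is the restriction of $H_{V_b}(k)$ to its range.
\item With $b$ understood, $\omega_y(k)=(k+iyb)^2-k^2=2iy\,b\cdot k-y^2|b|^2$.
\item $\Omega_b=\{k\in\C^d:|(k+m)^2-k^2|>2M\text{ for all }m\in\Lambda_b\setminus\{0\}\}$. We write $\Omega$ for this set when $b=0$, so that $m$ ranges over $\Lambda\setminus\{0\}$. For $\xi\in(\R^d)^N$, put $\Omega(\xi)=\bigcap_j(\Omega-\xi_j)$. These sets are open, since locally only finitely many $m$ matter.
\item $X_\alpha(V)$ is the set of points of $\cB_\alpha(V)$ at which each $\lambda_j$ is a simple eigenvalue of $H_V(k+\alpha_j)$.
\end{enumerate}
\end{remark}

\section{Technical Lemmas}\label{sec:lemmas}

In this section $V$ is any bounded real $\Gamma$-periodic function.

We first recall some standard facts from \cite{Kato,Chirka}. The family $H_V(k)$ is holomorphic and has compact resolvent. Near any of its points, $\cB_\alpha(V)$ is therefore given by $N$ equations $p_j(k,\lambda_j)=0$. Here $p_j$ is a monic polynomial in $\lambda_j$ with holomorphic coefficients, whose roots are the nearby eigenvalues with their multiplicities.

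Consequently, each irreducible component $Y$ has dimension $d$, and $Y\to\C^d$ is locally a finite branched covering. Its local degree is at most the product of the multiplicities of the $\lambda_j$. On $X_\alpha(V)$ the variable $k$ is a local coordinate, so a path in $X_\alpha(V)$ that meets $Y$ stays in $Y$. The complement of $X_\alpha(V)$ in $\cB_\alpha(V)$ is analytic. Hence $Y\cap X_\alpha(V)$, if nonempty, is path connected and dense in $Y$.

\begin{lemma}\label{l:basic}
\begin{enumerate}
\item[\rm(a)] Each eigenvalue of $H_V(k)$ lies within $\|V\|_\infty$ of $(k+m)^2$ for some $m\in\Lambda$. The same holds for $K_b(k)$, with $m\in\Lambda_b$.
\item[\rm(b)] For $k\in\Omega$, the disk $|\lambda-k^2|<M$ contains exactly one eigenvalue $\Phi_V(k)$ of $H_V(k)$. It is simple and holomorphic in $k$.
\item[\rm(c)] There is a constant $C$ such that, for all $k\in\C^d$, $\eta\in\R$ and $R\ge0$, at most $C(1+R)^d$ eigenvalues of $H_V(k)$ satisfy $\big|\lambda+|\im k|^2-i\eta\big|\le R$.
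\end{enumerate}
\end{lemma}

\begin{proof}
The operator $H_0(k)$ is diagonal with entries $(k+m)^2$, so a Neumann series gives (a). For $k\in\Omega$, it follows that the circle $|\lambda-k^2|=M$ avoids the spectrum of $H_{sV}(k)$ for $0\le s\le1$. The rank of the Riesz projection does not depend on $s$, which gives (b).

For (c), let $A_0=H_0(k)+|\im k|^2-i\eta+2M$. Its entries have real parts $|\re k+m|^2+2M$. Hence $\|A_0^{-1}V\|\le1/2$, and the Schatten $d$-norm of $(A_0+V)^{-1}$ is bounded uniformly in $k$ and $\eta$. By Weyl's inequality \cite{Simon}, the sum of $|z|^{-d}$ over the eigenvalues $z$ of $A_0+V$ is uniformly bounded. This implies (c).
\end{proof}

\begin{lemma}\label{l:omega}
\begin{enumerate}
\item[\rm(a)] If $Q\subset\Omega_b$ is compact, then $Q+iyb\subset\Omega$ for all large $y$.
\item[\rm(b)] For every $\xi\in(\R^d)^N$, the set $\Omega(\xi)$ is nonempty and connected.
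\end{enumerate}
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:difference}
(k+iyb+m)^2-(k+iyb)^2=2k\cdot m+|m|^2+2iy\,b\cdot m.
\end{equation}
For all but finitely many $m$, the real part exceeds $2M$ on $Q$, whatever $y$ is. For each remaining $m\notin\Lambda_b$, the imaginary part tends to infinity with $y$. For $m\in\Lambda_b$ the expression does not depend on $y$. This proves (a).

For (b), let $\mathcal A=\{b:\Lambda_b=\{0\}\}$ and $\mathcal A'=\{b:\operatorname{rank}\Lambda_b\le1\}$. The set $\mathcal A$ is dense in $\R^d$. The set $\mathcal A'$ is connected, since its complement is a countable union of subspaces of codimension two (and is empty if $d=1$).

If $b\in\mathcal A$, then $\Omega_b=\C^d$. By (a), applied to segments, there is a component $O(b)$ of $\Omega(\xi)$ such that, for each $a\in\R^d$, we have $a+iyb\in O(b)$ for large $y$. By \eqref{eq:difference}, a point of $\Omega(\xi)$ stays in $\Omega(\xi)$ when its imaginary part is multiplied by a factor greater than one. Therefore
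\begin{equation}\label{eq:ray}
a\in\R^d,\quad b\in\mathcal A,\quad y>0,\quad a+iyb\in\Omega(\xi)\quad\Longrightarrow\quad a+iyb\in O(b).
\end{equation}
Components are open, so each of them equals some $O(b)$. It remains to show that $O(b)$ does not depend on $b$.

Let $b_0\in\mathcal A'$. We claim that some $a\in\R^d$ satisfies $a+\xi_j\in\Omega_{b_0}$ for all $j$. This is clear if $b_0\in\mathcal A$. Otherwise $\Lambda_{b_0}=\Z\theta$, and we take $a=\kappa\theta$. The requirement becomes
\[
|\theta|^2\,|l|\,|x_j+l|>2M\quad\text{for }l\in\Z\setminus\{0\},\qquad\text{where }x_j=2\kappa+2\xi_j\cdot\theta/|\theta|^2.
\]
Choose $\kappa$ so that $\delta=\min_j\dist(x_j,\Z)>0$. Then $|l|\,|x_j+l|\ge\delta|x_j|/2$, so adding a large integer to $\kappa$ proves the claim.

By (a), $a+iyb_0\in\Omega(\xi)$ for some $y>0$. Applying \eqref{eq:ray} in a ball around this point, we see that $O(b)$ is the same for all $b\in\mathcal A$ near $b_0$. So $O$ extends to a locally constant function on the connected set $\mathcal A'$, and is constant.
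\end{proof}

\begin{definition}
The \emph{sheet with labels} $\xi\in(\R^d)^N$ is
\[
\Sigma_V(\xi)=\{(k,\Phi_V(k+\xi_1),\dots,\Phi_V(k+\xi_N)):k\in\Omega(\xi)\}.
\]
It is a connected open subset of $X_\xi(V)$. We denote by $Y_V(\xi)$ the unique irreducible component of $\cB_\xi(V)$ that contains it.
\end{definition}

The next lemma lifts a continuation for an averaged potential to a continuation for $V$.

\begin{lemma}\label{l:lift}
Let $b\in\R^d$ and $\xi\in(\R^d)^N$. Let $(k(s),\mu_1(s),\dots,\mu_N(s))$, $0\le s\le1$, be a continuous path along which $\mu_j(s)$ is a simple eigenvalue of $K_b(k(s)+\xi_j)$.
\begin{enumerate}
\item[\rm(a)] There is $\delta>0$ such that, for all large $y$ and all $s$ and $j$, the operator $H_V(k(s)+iyb+\xi_j)$ has exactly one eigenvalue $\lambda^y_j(s)$ within $\delta$ of $\mu_j(s)+\omega_y(k(s)+\xi_j)$. Moreover,
\[
p^y(s)=(k(s)+iyb,\lambda_1^y(s),\dots,\lambda_N^y(s))
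\]
is a continuous path in $X_\xi(V)$.
\item[\rm(b)] Suppose that, for some $s$ and $\xi'$, we have
\begin{equation}\label{eq:labels}
\xi_j'-\xi_j\in\Lambda_b,\qquad k(s)+\xi_j'\in\Omega_b,\qquad|\mu_j(s)-(k(s)+\xi_j')^2|<M
\end{equation}
for all $j$. Then $p^y(s)\in\Sigma_V(\xi')$ for all large $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k$ range over a compact set. The entries of $H_0(k+iyb)-\omega_y(k)+\tau$ are $(k+m)^2+2iy\,b\cdot m+\tau$. Fix $\tau>0$ so that their real parts are at least $2M+|m|^2/2$. As $y\to\infty$, the entries with $m\notin\Lambda_b$ tend to infinity, and the others do not change. So the inverse of this operator converges in norm to $(H_0(k)+\tau)^{-1}P_b$. Since $P_bVP_b=V_bP_b$, the Neumann series gives
\[
\big(H_V(k+iyb)-\omega_y(k)+\tau\big)^{-1}\longrightarrow(K_b(k)+\tau)^{-1}P_b
\]
in norm, uniformly in $k$.

By compactness, there is $\delta>0$ such that the closed disk of radius $\delta$ about $\mu_j(s)$ contains neither $-\tau$ nor another eigenvalue of $K_b(k(s)+\xi_j)$. Consider the Riesz projections of the resolvents above, for the images of these disks under $z\mapsto(z+\tau)^{-1}$. They converge uniformly in $s$, so they have rank one for large $y$. This proves (a).

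Since $\delta$ can be decreased, $\lambda_j^y(s)-\omega_y(k(s)+\xi_j)\to\mu_j(s)$. Under \eqref{eq:labels} we have $\omega_y(k(s)+\xi_j)=\omega_y(k(s)+\xi_j')$, and hence
\[
|\lambda_j^y(s)-(k(s)+iyb+\xi_j')^2|<M
\]
for large $y$. Also $k(s)+iyb+\xi'_j\in\Omega$, by Lemma~\ref{l:omega}(a). Now (b) follows from Lemma~\ref{l:basic}(b).
\end{proof}

In the direction of a period, all eigenvalues can be controlled at once. The reality of $V$ enters here.

\begin{lemma}\label{l:strip}
Let $\gamma\in\Gamma\setminus\{0\}$, $a\in\R^d$ and $\zeta\in\C$, with $y=\im\zeta\ge M$. Each eigenvalue of $H_V(a+\zeta\gamma)$ has a unique representation
\[
\lambda=\zeta^2|\gamma|^2+2\zeta t+\nu,\qquad t\in\gamma\cdot(a+\Lambda),\quad|\im\nu|\le M.
\]
We have $\re\nu\ge-M$. If $t=\gamma\cdot(a+m)$ with $m\in\Lambda$, then
\[
|\im\nu|\le\dist\big(\nu,\spec K_\gamma(a+m)\big)\le M^2/y.
\]
\end{lemma}

\begin{proof}
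Existence and the bound on $\re\nu$ follow from Lemma~\ref{l:basic}(a). Uniqueness holds because different values of $t$ differ by at least $2\pi$.

Let $u$ be a unit eigenvector. Put $T=\gamma\cdot(-i\nabla+a)$, and let $P$ be the orthogonal projection onto $\ker(T-t)$. The eigenvalue equation is
\begin{equation}\label{eq:eigen}
\big(H_0(a)+2\zeta(T-t)-\nu\big)u=-Vu.
\end{equation}
On the range of $1-P$, the entries of the diagonal operator on the left have modulus at least $4\pi y-M\ge2y$. Thus $\|(1-P)u\|\le M/(2y)$ and $\|Pu\|\ge1/2$. Applying $P$ to \eqref{eq:eigen} gives
\[
\|(PH_V(a)P-\nu)Pu\|=\|PV(1-P)u\|\le\frac{M^2}{y}\|Pu\|.
\]
On the range of $P$, the operator $PH_V(a)P$ is self-adjoint and unitarily equivalent to $K_\gamma(a+m)$. The last assertion follows.
\end{proof}

We call $t$ the \emph{type} of $\lambda$. It is locally constant as $\zeta$ and $\lambda$ vary. The following lemma says that a component cannot escape to $\re\nu=+\infty$ as $y$ grows.

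\begin{lemma}\label{l:escape}
Let $Y$ be an irreducible component of $\cB_\alpha(V)$, and let $b=\gamma\in\Gamma\setminus\{0\}$. For almost every $a\in\R^d$ there are $\xi\equiv\alpha$, eigenvalues $\mu_j$ of $K_\gamma(a+\xi_j)$, and points $(a+iy_n\gamma,\lambda_1^n,\dots,\lambda_N^n)\in Y$ such that
\[
y_n\to\infty,\qquad\lambda_j^n-\omega_{y_n}(a+\xi_j)\to\mu_j\quad(1\le j\le N).
\]
\end{lemma}

\begin{proof}
Fix $y_0\ge M$ with $NM^2/y_0<\pi/4$, and let $\mathbb H=\{\zeta:\im\zeta>y_0\}$.

\smallskip
\emph{Step 1: choice of $a$.} Let $u(k)$ be the supremum of $-\re(\lambda_1+\dots+\lambda_N)$ over the fiber of $Y$ above $k$, with $\sup\emptyset=-\infty$. By Lemma~\ref{l:basic}(a), the points of $Y$ with $k$ in a compact set and $\re\sum\lambda_j\le R$ form a compact set. So $\max(u,-R)$ is locally computed from finitely many finite branched coverings, and it is continuous and plurisubharmonic. Letting $R\to\infty$, we see that $u$ is plurisubharmonic. It is not identically $-\infty$, so the set of $k$ with empty fiber is pluripolar.

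A pluripolar set meets each translate of $\R^d$ in a null set. Hence, for almost every $a\in\R^d$, there is a point of $Y$ above $a+2iy_0\gamma$. Fix such an $a$ and such a point. Apply Lemma~\ref{l:strip} to its $j$th coordinate, with $a+\alpha_j$ in place of $a$. Write the resulting type as $t_j=\gamma\cdot(a+\xi_j)$, where $\xi\equiv\alpha$.

For $\zeta\in\mathbb H$, let $Y_\zeta$ be the set of points of $Y$ above $a+\zeta\gamma$ with types $t_1,\dots,t_N$. Each point is counted with the local degree of $Y\to\C^d$. On $Y_\zeta$, put $w=\nu_1+\dots+\nu_N$. By Lemmas~\ref{l:strip} and~\ref{l:basic}(c),
\begin{equation}\label{eq:count}
\re w\ge-NM,\qquad|\im w|\le\frac{NM^2}{\im\zeta},\qquad\#\{p\in Y_\zeta:\re w\le R\}\le C(1+R)^{Nd}
\end{equation}
for $R\ge0$. The constant $C$ is uniform as long as $\re\zeta$ is bounded. Define
\[
F(\zeta)=\sum_{Y_\zeta}e^{-w}.
\]

\smallskip
\emph{Step 2: $F$ is holomorphic.} This is a variant of the lemma of Ueda used in \cite{Liu}; we give a direct proof. Let $D$ be a disk with closure in $\mathbb H$. Suppose that $\psi(\zeta,w)$ is continuous and plurisubharmonic on $D\times\{|\im w|<\pi/4\}$, and vanishes for large $\re w$. Locally in $\zeta$, the sum $\sum_{Y_\zeta}\psi$ can be taken over the roots $w$ of one monic polynomial with holomorphic coefficients. So it is continuous, and subharmonic off a discrete set. It is therefore subharmonic on $D$.

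Let $g$ be a polynomial and $\varepsilon>0$, and put $f=\re\big(g(\zeta)e^{-w}+\varepsilon e^{-w/2}\big)$. For large $R_0$, the function $f$ is positive where $\re w\ge R_0$, and it has a positive lower bound where $R_0\le\re w\le R_0+1$. For $\delta>0$ below this bound, set
\[
\psi=\begin{cases}f-\delta,&\re w<R_0+1,\\ \max(f-\delta,0),&\re w>R_0.\end{cases}
\]
The two formulas agree on the overlap, so $\psi$ is of the kind just considered. We have $|\psi-f|\le\min(\delta,C'e^{-\re w/2})$, with $C'$ independent of $\delta$. By \eqref{eq:count}, $\sum_{Y_\zeta}\psi\to\sum_{Y_\zeta}f$ uniformly on $D$ as $\delta\to0$. Likewise, $\sum_{Y_\zeta}f\to\re(gF)$ uniformly as $\varepsilon\to0$.

Thus $\re(gF)$ is subharmonic for every polynomial $g$. Replacing $g$ by $-g$ shows that it is harmonic. So $F$ and $\zeta F$ are both harmonic, which forces $\partial F/\partial\bar\zeta=0$.

\smallskip
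\emph{Step 3: a lower bound for $F$.} Each term of $F$ has positive real part, and $Y_{2iy_0}\neq\emptyset$. By the minimum principle, $\re F>0$ on $\mathbb H$. Thus $\log F$ is holomorphic, and \eqref{eq:count} gives $|\arg F(\zeta)|\le NM^2/\im\zeta$. For $y>2y_0$, apply the gradient estimate to the harmonic function $\arg F$ on the disk of radius $y/2$ about $iy$. It gives
\[
|(\log F)'(iy)|\le C''/y^2.
\]
This bound is integrable. Hence $|F(iy)|\ge c>0$ for all $y>2y_0$.

By \eqref{eq:count}, there is $R$, independent of $y$, such that the terms with $\re w>R$ contribute less than $c$ to $|F(iy)|$. So each $Y_{iy}$ contains a point with $\re w\le R$. At these points all the $\nu_j$ are bounded, since $\re\nu_j\ge-M$. Along a sequence $y_n\to\infty$ they converge to limits $\mu_j$. By Lemma~\ref{l:strip}, $\mu_j\in\spec K_\gamma(a+\xi_j)$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{sec:proof}

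We first show that every component has labels.

\begin{prop}\label{p:label}
Let $V$ be bounded, real and $\Gamma$-periodic.
\begin{enumerate}
\item[\rm(a)] For all $N$ and $\alpha$, every irreducible component of $\cB_\alpha(V)$ equals $Y_V(\xi)$ for some $\xi\equiv\alpha$.
\item[\rm(b)] For almost every $k\in\R^d$, all eigenvalues of $H_V(k)$ are simple.
\end{enumerate}
\end{prop}

\begin{proof}
For any given potential, (a) implies (b). Indeed, by (a) with $N=1$, the multiple eigenvalues form an analytic subset of the Bloch variety of dimension less than $d$. So none of the local polynomials defining the Bloch variety has identically zero discriminant. Countably many of these polynomials suffice, and the zeros of each discriminant meet $\R^d$ in a null set.

If $V$ is constant, the components are the graphs $\lambda_j=(k+\xi_j)^2+V$, and (a) holds. Averaging successively along a basis of $\Gamma$ turns any $V$ into a constant. It is therefore enough to prove (a) for $V$, assuming (a) and (b) for $V_\gamma$ with some $\gamma\in\Gamma\setminus\{0\}$.

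Let $Y$ be a component of $\cB_\alpha(V)$. Take $a$, $\xi$ and $\mu_j$ as in Lemma~\ref{l:escape}. By (b) for $V_\gamma$, we may choose $a$ so that $(a,\mu_1,\dots,\mu_N)\in X_\alpha(V_\gamma)$. By (a) for $V_\gamma$, there is a path $(k(s),\mu_1(s),\dots,\mu_N(s))$ in $X_\alpha(V_\gamma)$ from this point to a sheet $\Sigma_{V_\gamma}(\xi')$, with $\xi'\equiv\alpha$.

The Riesz projection of $H_{V_\gamma}(k(s)+\xi_j)$ at $\mu_j(s)$ has rank one, is continuous in $s$, and commutes with $P_\gamma$. Its product with $P_\gamma$ therefore has constant rank. So $\mu_j(s)$ is a simple eigenvalue of $K_\gamma(k(s)+\xi_j)$ for all $s$.

By Lemma~\ref{l:basic}(a), $|\mu_j(1)-(k(1)+\xi_j+m)^2|<M$ for some $m\in\Lambda_\gamma$. We also have $|\mu_j(1)-(k(1)+\xi_j')^2|<M$ and $k(1)+\xi_j'\in\Omega$. These force $\xi_j'=\xi_j+m$. Hence \eqref{eq:labels} holds at $s=1$.

Apply Lemma~\ref{l:lift} with $b=\gamma$ and $y=y_n$, for large $n$. By the uniqueness in part (a) of that lemma, $p^{y_n}(0)$ is the point of $Y$ provided by Lemma~\ref{l:escape}. By part (b), $p^{y_n}(1)\in\Sigma_V(\xi')$. Thus $Y=Y_V(\xi')$.
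\end{proof}

Next we identify labels that give the same component. A permutation $g$ of the set $\R^d$ acts on tuples coordinatewise. We write $\supp g=\{x:gx\ne x\}$. The following proposition is proved in Section~\ref{sec:hill}.

\begin{prop}\label{p:reflect}
Let $V$ be bounded, real and $\Gamma$-periodic. There are a set $S\subset\Lambda\setminus\{0\}$ and a group $G$ of permutations of $\R^d$ with the following properties.
\begin{enumerate}
\item[\rm(a)] $Y_V(g\xi)=Y_V(\xi)$ for all $g\in G$, all $N$ and all $\xi\in(\R^d)^N$.
\item[\rm(b)] $G$ is normalized by all translations of $\R^d$. For each $g\in G$, the set $\{gx-x:x\in\R^d\}$ is a finite subset of $\Lambda$.
\item[\rm(c)] For $m\in S$ and $x\in\R^d$, there is $\sigma\in G$ with $\sigma x=x+m$ whose support lies in finitely many hyperplanes orthogonal to $m$.
\item[\rm(d)] Each frequency $m$ of $V$ belongs to the group generated by $S\cap\R m$.
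\end{enumerate}
\end{prop}

\begin{prop}\label{p:group}
Under $(A_1)$ and $(A_2)$, the group $G$ contains every even permutation with finite support contained in a coset of $\Lambda$.
\end{prop}

\begin{proof}
By Proposition~\ref{p:reflect}(d), $S$ generates $\Lambda$, and
\begin{equation}\label{eq:connected}
S\not\subset U\cup U^\perp\qquad\text{for every subspace }\{0\}\ne U\ne\R^d.
\end{equation}
We use three elementary facts about permutations. Let $A=\supp g\cap\supp g'$ and $[g,g']=gg'g^{-1}g'^{-1}$. First, $\supp[g,g']\subset A\cup gA\cup g'A$. Second, $[g,g']$ is a $3$-cycle if $A$ is a single point. Third, a family of $3$-cycles whose supports are connected by chains of intersections generates the alternating group on the union of the supports.

\smallskip
\emph{Step 1: an element with finite support.} For a subspace $U$, call $g$ \emph{$U$-supported} if $\supp g$ lies in finitely many translates of $U$. Suppose that $g\in G$ is $U$-supported and $g'\in G$ is $U'$-supported. By the first fact and Proposition~\ref{p:reflect}(b), $[g,g']$ is $(U\cap U')$-supported.

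Choose a $U$-supported element $g\ne1$ of $G$ with $\dim U$ minimal. Since $S\neq\emptyset$, Proposition~\ref{p:reflect}(c) gives $U\ne\R^d$. Let $m\in S\setminus U^\perp$ and $x\in\supp g$, and take $\sigma$ as in Proposition~\ref{p:reflect}(c). The subspace $U\cap m^\perp$ is smaller than $U$, so $[g,\sigma]=1$ by minimality. Hence $\sigma$ preserves $\supp g$, and $x+m\in\supp g$.

Repeating the argument gives $x+lm\in\supp g$ for all $l\ge0$. Two of these points lie in the same translate of $U$, so $m\in U$. We have shown that $S\subset U\cup U^\perp$. By \eqref{eq:connected}, $U=\{0\}$, so $g$ has finite support.

\smallskip
\emph{Step 2: a $3$-cycle.} Take a linear functional that is injective on $\supp g$. Let $x^+$ and $x^-$ be the points of $\supp g$ where it is largest and smallest. Conjugating $g$ by the translation by $x^+-x^-$ gives $g'\in G$ with $\supp g\cap\supp g'=\{x^+\}$. So $G$ contains a $3$-cycle.

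\smallskip
\emph{Step 3: all $3$-cycles.} Consider the equivalence relation on $\R^d$ generated by declaring the three points of each $3$-cycle in $G$ equivalent. It is invariant under translations. Its classes are therefore the cosets of a subgroup $\Lambda'$, and $\{0\}\ne\Lambda'\subset\Lambda$. The group $G$ permutes these classes. By the third fact, it contains the alternating group of each class.

Let $U$ be the span of $\Lambda'$, and let $m\in S\setminus U^\perp$. Take $\sigma$ as in Proposition~\ref{p:reflect}(c), with $\sigma0=m$. Finitely many hyperplanes orthogonal to $m$ cannot cover $\Lambda'$. So $\sigma$ fixes a point of $\Lambda'$, and hence maps this class to itself. It follows that $m\in\Lambda'$.

Thus $S\subset\Lambda'\cup U^\perp$. By \eqref{eq:connected}, $U=\R^d$. Hence $S\subset\Lambda'$, and $\Lambda'=\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
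By Proposition~\ref{p:label}, every component is $Y_V(\xi)$ for some $\xi\equiv\alpha$. If two entries of $\xi$ coincide, this component is trivial. If $\xi_i-\xi_j\in\Lambda\setminus\{0\}$, then $\lambda_i\neq\lambda_j$ on $\Sigma_V(\xi)$, because the two eigenvalues lie in disjoint disks. So the nontrivial components are exactly the $Y_V(\xi)$ for which $\xi$ has distinct entries.

Let $\xi\equiv\xi'\equiv\alpha$ both have distinct entries. Each coset of $\Lambda$ is infinite, so its alternating group is $N$-transitive. By Proposition~\ref{p:group}, $\xi'=g\xi$ for some $g\in G$. By Proposition~\ref{p:reflect}(a), $Y_V(\xi')=Y_V(\xi)$.
\end{proof}

\section{Floquet Theory for the One-Dimensional Averages}\label{sec:hill}

Let $q$ be a bounded real $2\pi$-periodic function. Let $D(\lambda)$ be the trace of the monodromy matrix of $-u''+qu=\lambda u$, and let $L(\kappa)=(-i\,d/dx+\kappa)^2+q$ act in $L^2(\R/2\pi\Z)$. We number the finite gaps of the Hill operator by $1,2,\dots$, including the closed ones. We need the following classical results.

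\begin{enumerate}
\item[(H1)] The eigenvalues of $L(\kappa)$ are the roots of $D(\lambda)=2\cos2\pi\kappa$. A simple root is a simple eigenvalue.

\item[(H2)] (Marchenko and Ostrovskii \cite{MO}.) There are heights $h_l=h_{-l}\ge0$, with $h_0=0$ and $h_l\to0$, such that for $l\ge1$ the $l$th gap is open exactly when $h_l>0$. On the comb domain
\[
\mathcal C=\{\im\kappa>0\}\setminus\bigcup_{l\in\Z}\{l/2+i\eta:0<\eta\le h_l\}
\]
there is a holomorphic function $\varphi$ with
\[
D(\varphi(\kappa))=2\cos2\pi\kappa,\qquad\varphi(-\bar\kappa)=\overline{\varphi(\kappa)}.
\]
It extends continuously to each side of each slit. For $0<\eta<h_l$, the two boundary values $\varphi(l/2\pm0+i\eta)$ are real points of the $|l|$th gap, and $D'\neq0$ at both.

(Explicitly, $\varphi=\lambda_0+z^2$, where $\lambda_0$ is the bottom of the spectrum and $z$ is the normalized conformal map of $\mathcal C$ onto the upper half-plane.)

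\item[(H3)] (Borg \cite{Borg}, Hochstadt \cite{Hochstadt}.) If all gaps are closed, then $q$ is constant. If the index of every open gap is divisible by $p$, then $q$ has period $2\pi/p$.
\end{enumerate}

No smoothness is needed in (H3). It also follows from the bijection in \cite{MO} between real $L^2$ potentials and their spectral data, since the data of $q$ are then those of a potential with period $2\pi/p$.

We note two consequences of (H2). Differentiating the first identity shows that $D'(\varphi(\kappa))\ne0$ on $\mathcal C$. So $\varphi(\kappa)$ is a simple eigenvalue of $L(\kappa)$. Moreover,
\begin{equation}\label{eq:asymptotic}
|\varphi(\kappa)-\kappa^2|\le\|q\|_\infty\qquad\text{if $\im\kappa$ is large}.
\end{equation}
Indeed, for large $\im\kappa$ the closed disks of radius $\|q\|_\infty$ about $(\kappa+l)^2$, $l\in\Z$, are disjoint. One of them contains $\varphi(\kappa)$, and by continuity its index $l$ is constant. Since $\varphi$ is real on the imaginary axis, $l=0$.

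\begin{proof}[Proof of Proposition~\ref{p:reflect}]
On each line spanned by a vector of $\Lambda$, choose a primitive vector $\theta\in\Lambda$. Put
\[
q_\theta(x)=|\theta|^{-2}\sum_{l\in\Z}\widehat V(l\theta)e^{ilx},
\]
and let $h(l\theta)$ be the height $h_l$ for $q_\theta$. This defines an even function $h$ on $\Lambda$. Let $S=\{m:h(m)>0\}$. Then (d) is (H3).

Let $\Pi=\{x:x\cdot\theta=c|\theta|^2\}$ be a hyperplane orthogonal to $\theta$, let $r_\Pi$ be the reflection in $\Pi$, and let $\eta>0$. Define the \emph{partial reflection}
\[
\sigma_{\Pi,\eta}(x)=\begin{cases}r_\Pi x&\text{if }x-r_\Pi x\in\Lambda\text{ and }h(x-r_\Pi x)>\eta,\\ x&\text{otherwise.}\end{cases}
\]
This is an involution of $\R^d$. Let $G$ be the group generated by all partial reflections.

Conjugation by a translation only moves $\Pi$, and $h(l\theta)>\eta$ for only finitely many $l$. This gives (b). For (c), let $\Pi$ be the perpendicular bisector of $x$ and $x+m$, and take $\eta<h(m)$.

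It remains to prove (a) for $g=\sigma_{\Pi,\eta}$. Increasing $\eta$ slightly does not change $g$, so we may assume that $\eta$ is not one of the heights of $q_\theta$. Choose $b\in\theta^\perp$ with $\Lambda_b=\Z\theta$. A generic $b\in\theta^\perp$ will do, and $b=0$ if $d=1$. Then $V_b(x)=|\theta|^2q_\theta(\theta\cdot x)$, so $|\theta|^2\|q_\theta\|_\infty<M$.

Write $\xi_j=(c+x_j)\theta+\xi_j^\perp$, with $x_j\in\R$ and $\xi_j^\perp\perp\theta$. For $k=(\kappa-c)\theta$ we have
\[
K_b(k+\xi_j)\cong|\xi_j^\perp|^2+|\theta|^2L(\kappa+x_j),
\]
where $L$ is formed with $q_\theta$. Choose $\varepsilon>0$ so that, for every $j$, the interval $[x_j-\varepsilon,x_j+\varepsilon]$ contains no point of $\frac12\Z$ other than possibly $x_j$. For large $R$, let $\kappa$ run along the polygonal path
\[
-\varepsilon+iR\ \longrightarrow\ -\varepsilon+i\eta\ \longrightarrow\ \varepsilon+i\eta\ \longrightarrow\ \varepsilon+iR.
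\]
We follow the eigenvalue of $L(\kappa+x_j)$ that starts as $\varphi(\kappa+x_j)$.

Suppose first that $x_j=l/2$ with $l\in\Z$ and $h_l>\eta$. Then $\kappa+x_j$ crosses a slit. By the symmetry in (H2) and the reality of the boundary values,
\[
\varphi(l/2-0+i\eta)=\varphi(-l/2+0+i\eta).
\]
So the eigenvalue continues as $\varphi(\kappa+x_j-l)$, and it is simple along the whole path, including at the crossing. In this case $g\xi_j=\xi_j-l\theta$.

In all other cases $\kappa+x_j$ stays in $\mathcal C$. The eigenvalue remains $\varphi(\kappa+x_j)$, and $g\xi_j=\xi_j$.

We have obtained a path of simple eigenvalues of the operators $K_b(k+\xi_j)$. For large $R$, \eqref{eq:asymptotic} shows that \eqref{eq:labels} holds with $\xi'=\xi$ at the initial point, and with $\xi'=g\xi$ at the final point. By Lemma~\ref{l:lift}, a path in $X_\xi(V)$ joins $\Sigma_V(\xi)$ to $\Sigma_V(g\xi)$. This proves (a).
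\end{proof}

\section{Proof of Theorem~\ref{t:intro} and Examples}\label{sec:last}

\begin{proof}[Proof of Theorem~\ref{t:relations}]
Assume first that $V$ satisfies $(A_1)$ and $(A_2)$. Let the pairs $(n_j,\alpha_j\bmod\Lambda)$ be distinct. Suppose that
\[
R\big(k,E_{n_1}(k+\alpha_1),\dots,E_{n_N}(k+\alpha_N)\big)=0
\]
on a set of positive measure, where $R$ is a polynomial with entire coefficients.

By Proposition~\ref{p:label}(b), this set has a point of density at which all the eigenvalues involved are simple. Near that point they are holomorphic, so the relation holds in a complex neighborhood. Thus $R$ vanishes on an open part of a nontrivial component of $\cB_\alpha(V)$, and hence on all of that component.

By Theorem~\ref{t:main} there is no other nontrivial component. So $R$ vanishes at every point of $\cB_\alpha(V)$ whose coordinates $\lambda_j$ are distinct. For real $k$, choose pairwise disjoint infinite sets $A_j\subset\spec H_V(k+\alpha_j)$. The polynomial $R(k,\cdot)$ vanishes on $A_1\times\dots\times A_N$, so it is zero. Hence $R=0$.

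In the general case, the same density argument shows that a relation on a set of positive measure holds on a product of open balls in $U_0,\dots,U_r$. Fix all variables except the one in $U_1$, and apply the first case to $V_1$. It shows that the coefficient of each monomial in the functions with $i=1$ vanishes. These coefficients are relations among the functions with $i\ge2$. After $r$ such steps, all coefficients of $R$ vanish on an open subset of $\R^d$. So they vanish identically.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:intro}]
Theorem~\ref{t:main} gives (i)$\Rightarrow$(ii), and (ii)$\Rightarrow$(iii) is clear. Theorem~\ref{t:relations} gives (i)$\Rightarrow$(iv). There are only countably many polynomials over $\Q$, so (iv)$\Rightarrow$(v). Clearly (v)$\Rightarrow$(vi). It remains to show that (iii) and (vi) fail if $V$ is separable.

Suppose that the frequencies lie in $U\cup U^\perp$. By $(A_1)$, $\Lambda=(\Lambda\cap U)\oplus(\Lambda\cap U^\perp)$. Write $k=k'+k''$ accordingly. The eigenvalues of $H_V(k)$, with multiplicity, are the sums $\mu_i(k')+\nu_j(k'')$ of the band functions of the two summands. The identity
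\[
(\mu_1+\nu_1)+(\mu_2+\nu_2)=(\mu_1+\nu_2)+(\mu_2+\nu_1)
\]
shows that (vi) fails.

Now take a real $k$ at which all eigenvalues are simple. Let $Y$ and $Y'$ be the components of $B^{(2)}$ through
\[
(k,\mu_1+\nu_1,\mu_2+\nu_1)\qquad\text{and}\qquad(k,\mu_1+\nu_1,\mu_1+\nu_2),
\]
respectively. On the connected manifold $Y\cap X_{(0,0)}(V)$, the derivatives of $\lambda_1-\lambda_2$ along $U^\perp$ vanish identically. On $Y'$ the same holds along $U$. If $Y'$ were a translate of $Y$, then $\lambda_1-\lambda_2$ would be constant on $Y$.

However, by Proposition~\ref{p:label}, $Y$ contains a sheet $\Sigma_V(\xi)$ with $m=\xi_1-\xi_2\in\Lambda\setminus\{0\}$. On this sheet $\lambda_1-\lambda_2-2k\cdot m$ is bounded. The function $k\cdot m$ is unbounded there, since $\Omega(\xi)$ contains $iyb$ for large $y$ whenever $\Lambda_b=\{0\}$. So $Y'$ is not a translate of $Y$, and (iii) fails.
\end{proof}

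\begin{proof}[Proof of Corollary~\ref{c:loop}]
The two lists define points of $B^{(N)}\cap X_{(0,\dots,0)}(V)$. This set is path connected, because $B^{(N)}$ is irreducible. The projection to $\C^d$ of a path joining the two points is the required loop.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:lattice}]
As seen above, a separable potential satisfying $(A_1)$ splits $\Lambda$, and hence $\Gamma$, into an orthogonal sum. So (i) holds if $\Gamma$ has no such splitting.

In an orthogonal sum, each shortest nonzero vector lies in one summand. For each of the three lattices named, the shortest vectors span the space and cannot be divided into two nonempty mutually orthogonal sets. So these lattices do not split.
\end{proof}

\begin{remark}
On the square lattice both alternatives occur. Let
\[
V(x)=\cos x_1+\cos x_2+\varepsilon\cos(x_1+x_2),\qquad\varepsilon\in\R.
\]
For $\varepsilon=0$, the eigenvalues satisfy infinitely many four-term linear relations at every $k$. For each $\varepsilon\neq0$, the frequency $(1,1)$ is orthogonal to neither $(1,0)$ nor $(0,1)$, so the band functions satisfy no algebraic relation at all. The Bloch variety is irreducible modulo periodicity in both cases, so the difference first appears in $B^{(2)}$.
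\end{remark}

\end{document}
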